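\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\F{\mathbf{F}}
\def\P{\mathbf{P}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\G{\mathbf{G}}
\def\AA{\mathsf{A}}
\def\MM{\mathsf{M}}
\def\cO{\mathcal{O}}
\def\cW{\mathcal{W}}
\def\cI{\mathcal{I}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\m{\mathfrak{m}}
\def\oo{\mathfrak{o}}
\def\ord{\mathrm{ord}}
\newcommand{\fr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\No}{N}

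\title[Prescribed slopes in Kummer towers]{Prescribed slopes in Kummer towers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth projective curve $C$ over $\overline{\F}_p$ carries a function $x$ with the following property: for all $m$ prime to $p$, the $p$-divisible group of the covering $y^m=x$ is the product of $m$ copies of that of $C$ and of an ordinary group. The $L$-functions attached to $x$ and to all non-trivial multiplicative characters then have one and the same Newton polygon.

It follows that, in every characteristic, $m$ copies of an arbitrary symmetric Newton polygon or Ekedahl--Oort type occur for a smooth curve once an ordinary part of dimension $O(m)$ is added. Thus every non-ordinary polygon or type gives rise to infinitely many unlikely intersections with the open Torelli locus.

The proof shows that the conditions imposed by all the characters reduce to finitely many equations, whose number does not depend on the number of branch points.
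\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and set $k:=\overline{\F}_p$. Which Newton polygons, and which Ekedahl--Oort types, belong to Jacobians of smooth curves over $k$? The moduli space $\MM_g$ has dimension $3g-3$, whereas the strata of the moduli space $\AA_g$ of principally polarized abelian varieties can have codimension of order $g^2$. When a stratum of codimension greater than $3g-3$ contains the Jacobian of a smooth curve, one speaks of an \emph{unlikely intersection}. Oort expected that such strata should be missed when the slopes have large denominators. He also conjectured that the sum of the polygons of two smooth curves is again the polygon of a smooth curve \cite[8.5.4 and 8.5.7]{oo05}.

Here the sum $\xi\oplus\xi'$ is obtained by collecting the slopes of both polygons, $\xi^m$ is the sum of $m$ copies of $\xi$, and $\ord$ is the polygon of an ordinary elliptic curve. We use the same notation for Ekedahl--Oort types, that is, for isomorphism classes of $p$-torsion group schemes of principally polarized abelian varieties.

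Our main result provides, above any given curve, an infinite tower in which the $p$-divisible groups are completely known.

\begin{theorem}
\label{main}
Let $C$ be a smooth connected projective curve over $k$. There exists a non-constant function $x$ on $C$, with simple zeros and poles, such that the following holds. If $n$ is the degree of $x$, then for every $m$ prime to $p$ the smooth curve $C_m$ with equation $y^m=x$ satisfies
\[
J(C_m)[p^\infty]\simeq J(C)[p^\infty]^m\times\left(\mu_{p^\infty}\times\Q_p/\Z_p\right)^{(m-1)(n-1)}.
\]
\end{theorem}

Choosing $C$ suitably, we can prescribe the slopes at will.

\begin{theorem}
\label{unlikely}
Let $\xi$ be a symmetric Newton polygon, or an Ekedahl--Oort type. There exist integers $f\geq 0$, $n\geq 1$ and a finite field $\F_q\subset k$ such that, for every $m$ prime to $p$, some smooth curve over $\F_q$ has Newton polygon, or Ekedahl--Oort type,
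\[
\xi^m\oplus\ord^{mf+(m-1)(n-1)}.
\]
If $\xi$ is not ordinary, there is a constant $\kappa>0$ such that the corresponding stratum has codimension at least $\kappa g_m^2$ in $\AA_{g_m}$, where $g_m$ is the genus of that curve. In particular the intersection is unlikely for all large $m$.
\end{theorem}

For instance, in each characteristic there are curves of unbounded genus over a fixed finite field whose only slopes are $0$, $\frac{5}{11}$, $\frac{6}{11}$ and $1$, and for which $\frac5{11}$ accounts for a proportion of the slopes that is bounded away from zero. The same holds with any rational number between $0$ and $1$ in place of $\frac5{11}$.

Let us compare with earlier work. The closest result is due to Li, Mantovan, Pries and Tang \cite{lmpt}: if $u$ is the $\mu$-ordinary polygon of a family of cyclic coverings of $\P^1$ of degree $n$ prime to $p$, and if $u$ occurs in the family, then $u^m\oplus\ord^{(m-1)(n-1)}$ occurs for a smooth curve for every $m$. Blache \cite{bla}, sharpening a theorem of Bouw on $p$-ranks \cite{bouw}, has proved that $u$ always occurs. Theorem \ref{main} gives a formula of the same shape with the polygon of an arbitrary curve in place of $u$, at the price of a larger $n$ and of the restriction $p\nmid m$. It also determines the $p$-divisible group up to isomorphism.

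Other unlikely intersections come from Artin--Schreier curves \cite{vv} and from quotients of Fermat curves \cite{sch}. In these constructions, as in that of \cite{lmpt} just recalled, the slopes are dictated by a group action and cannot be chosen. When no restriction is put on the slopes, Pries has shown that all polygons of $p$-rank at least $g-4$ occur \cite{pri}. Pries and Ulmer have shown that every $\mathrm{BT}_1$ group scheme is a direct factor of the $p$-torsion of some Jacobian \cite{pu}, the complementary factor being in general far from ordinary. For regularity phenomena in wildly ramified towers, see \cite{bc}.

We do not settle Oort's conjecture. The ordinary factor in Theorem \ref{main} is inherent in our method, and our bound for $n$ grows with $p$.

Theorem \ref{main} is contained in the more precise Theorem \ref{main2}, which we now describe. Fix a separable map $z:C\to\P^1$ and look for $x$ in the form
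\[
x=\prod_{i=1}^d\frac{z-\alpha_i}{z-\beta_i}.
\]
For given distinct $\beta_i$ outside the branch locus of $z$, we prove that the suitable $\alpha_i$ fill a subvariety whose codimension is bounded independently of $d$. When $z$ is an abelian covering of order prime to $p$, so are all the maps $C_m\to\P^1$, and the generic members of their Hurwitz spaces are $\mu$-ordinary by \cite{bla}. On our subvariety, on the contrary, the non-ordinary part of $C$, however special it may be, is reproduced for every twist by a character of $x$ at once; see Corollary \ref{Lfunctions}.

The proof combines two observations. The first is that a truncation of the Dieudonn\'e module attached to a character depends only on a bounded block of the base $p$ digits of this character. Dependence on digits is a classical theme: it underlies Stickelberger's theorem, Dwork's Boyarsky principle \cite{dw}, and the computations of \cite{bouw,tam,bla}. Since all blocks already appear in a single covering $C_{m_0}$, this covering controls the whole tower.

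The second observation concerns the limit $\alpha_i\to\beta_i$, in which $C_{m_0}$ degenerates into $m_0$ copies of $C$ joined by rational curves. Increasing $d$ adds parameters, but enlarges only the toric part of the limit Jacobian. The number of equations to be satisfied is governed by the abelian part, so it stays bounded, and Krull's height theorem provides non-trivial solutions.

Section \ref{sec1} establishes the dependence on digits. In Section \ref{sec2} we reduce to one covering and solve the equations. Section \ref{sec3} passes from truncated modules to $p$-divisible groups, and Section \ref{sec4} constructs the base curves needed for Theorem \ref{unlikely}.

\section{Dieudonn\'e modules of Kummer coverings and base $p$ digits}
\label{sec1}

In this section and the next, we fix an integer $N\geq 1$, a smooth connected projective curve $C$ of genus $g$ over $k$, and a finite separable map $z:C\to\P^1$. The integer $N$ will be chosen in Section \ref{sec3}.

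We write $W$ for Witt vectors, $W_N$ for Witt vectors of length $N$, and $[a]$ for the Teichm\"uller representative of $a$. In characteristic $p$ we consider the two endomorphisms of $W_N$ given by
\[
F(a_0,\ldots,a_{N-1})=(a_0^p,\ldots,a_{N-1}^p),\qquad V(a_0,\ldots,a_{N-1})=(0,a_0,\ldots,a_{N-2}).
\]

\subsection{Truncated Dieudonn\'e modules}

By a \emph{nodal curve} over a $k$-algebra $B$, we mean a flat projective $B$-scheme of finite presentation whose geometric fibers are connected reduced curves with at most ordinary double points.

\begin{definition}
Let $Y$ be a nodal curve over a perfect $k$-algebra $B$. Its \emph{truncated Dieudonn\'e module} is
\[
D(Y):=H^1(Y,W_N\cO_Y)/F^NH^1(Y,W_N\cO_Y).
\]
It is a $W_N(B)$-module, endowed with the semilinear operators $F$ and $V$.
\end{definition}

\begin{lemma}
\label{basechange}
The $W_N(B)$-module $D(Y)$ is finitely presented, and its formation commutes with every base change $B\to B'$ between perfect $k$-algebras.
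\end{lemma}

\begin{proof}
We have $H^0(Y,\cO_Y)=B$ and $H^2(Y,\cO_Y)=0$, and $H^1(Y,\cO_Y)$ is a finite projective $B$-module compatible with base change. As $H^0(Y,W_i\cO_Y)=W_i(B)$ for all $i$, we get exact sequences
\[
0\to H^1(Y,\cO_Y)\xrightarrow{V^{i}}H^1(Y,W_{i+1}\cO_Y)\to H^1(Y,W_i\cO_Y)\to 0.
\]
The ring $W(B)$ acts on the first term through $W(B)/p=B$, followed by the automorphism $b\mapsto b^{p^i}$. By induction on $i$ and the five lemma, $H^1(Y,W_N\cO_Y)$ is finitely presented and compatible with base change. Both properties pass to the cokernel of $F^N$, since this map is semilinear with respect to an automorphism of $W_N(B)$.
\end{proof}

The group scheme $\Pic^0_{Y/B}$ is smooth with semi-abelian fibers \cite[9.4, Theorem 1]{blr}. Let $M(Y)$ be the Cartier module of $p$-typical curves of its formal group. Our convention is that the Cartier module of $\widehat{\G}_m$ is $W(B)$, with its usual operators $F$ and $V$. The next lemma is due to Artin and Mazur \cite{am}; we recall the argument since $B$ need not be a field.

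\begin{lemma}
\label{cartier}
Assume that $Y$ is the union of two affine open subsets $U_0$ and $U_1$. There is an isomorphism
\[
D(Y)\simeq M(Y)/\left(F^NM(Y)+V^NM(Y)\right),
\]
compatible with $F$ and $V$, and functorial in $Y$ and $B$.
\end{lemma}

\begin{proof}
The points of the formal group with values in $\mathfrak{n}_i:=tB[t]/(t^i)$ form the group $H^1(Y,1+\mathfrak{n}_i\otimes\cO_Y)$, which we compute with the \v{C}ech complex of $(U_0,U_1)$. The terms of this complex form surjective systems when $i$ varies, and so do the groups $H^0=1+\mathfrak{n}_i$. Passing to the limit, the group of all curves is the cokernel of
\[
\left(1+t\cO(U_0)[[t]]\right)\times\left(1+t\cO(U_1)[[t]]\right)\longrightarrow 1+t\cO(U_0\cap U_1)[[t]].
\]
Taking $p$-typical parts identifies $M(Y)$ with the cokernel of
\[
W(\cO(U_0))\times W(\cO(U_1))\longrightarrow W(\cO(U_0\cap U_1)).
\]
Hence $M(Y)/V^NM(Y)=H^1(Y,W_N\cO_Y)$, and it remains to divide by the image of $F^N$.
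\end{proof}

Suppose that $Y$ is smooth over $k$. Then $J(Y)[p^\infty]$ is the product of an \'etale group, a multiplicative group and a local-local group. The operator $F$ is bijective on the Cartier module of the multiplicative factor. Denoting by $M$ the Cartier--Dieudonn\'e module of the local-local factor, we obtain
\begin{equation}
\label{smoothcase}
D(Y)\simeq M/(F^NM+V^NM).
\end{equation}
Nodes and rational components do not contribute:

\begin{lemma}
\label{normalization}
Let $Y$ be a nodal curve over $k$, and let $Y_1',\ldots,Y_s'$ be the components of its normalization. Restriction induces an isomorphism $D(Y)\simeq\bigoplus_i D(Y_i')$. Moreover $D(\P^1)=0$.
\end{lemma}

\begin{proof}
If $\nu:Y'\to Y$ is the normalization, the quotient $\nu_*W_N\cO_{Y'}/W_N\cO_Y$ is a sum of copies of $W_N(k)$, one at each node. Thus $H^1(Y,W_N\cO_Y)\to H^1(Y',W_N\cO_{Y'})$ is onto, and $F$ is surjective on its kernel. This kernel therefore lies in the image of $F^N$. The last assertion follows from $H^1(\P^1,\cO)=0$.
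\end{proof}

\subsection{A family of coverings}

Let $d\geq 1$. We denote by $S$ the affine variety of monic polynomials of degree $d$ whose roots are simple and are not branch points of $z$. It is open in the affine space of dimension $d$. We fix a point $P\in S(k)$.

Let $B$ be a $k$-algebra and $Q\in S(B)$. The polynomials $P(z)$ and $Q(z)$ define sections $s_P$ and $s_Q$ of $z^*\cO(d)$, with simple zeros in each fiber. For $m$ prime to $p$, we set
\[
Y_m=Y_m(Q):=\left\{s_P\,y_1^m=s_Q\,y_0^m\right\}\subset C\times\P^1\times\Spec B,\qquad y:=y_1/y_0 .
\]
This is a relative Cartier divisor, so it is flat over $B$. The group $\mu_m=\mu_m(k)$ acts on it by multiplying $y$.

Let us describe a geometric fiber. It is the union of the smooth curve $y^m=Q(z)/P(z)$ and of the lines $\{u\}\times\P^1$, where $u$ runs over the common zeros of $s_P$ and $s_Q$. The function $Q(z)/P(z)$ is a unit at such a point $u$, so each line meets the smooth curve transversally at $m$ points. There are two cases.
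\begin{itemize}
\item[(i)] If $Q=P$, the smooth curve is the disjoint union of the $C\times\{\zeta\}$ for $\zeta\in\mu_m$, and these are joined by the lines.
\item[(ii)] If $Q\neq P$, the function $Q(z)/P(z)$ is not constant and has simple zeros and poles. The smooth curve is then connected, and we denote it by $C_m$.
\end{itemize}
In particular $Y_m$ is a nodal curve over $B$.

On $Y_1$ we write $x$ instead of $y$. The map $\pi:Y_m\to Y_1$ defined by $x=y^m$ is a base change of the $m$-th power map of $\P^1$. Set
\[
\Lambda:=\Z_{(p)}/\Z,\qquad \Lambda_m:=\tfrac1m\Z/\Z\subset\Lambda,
\]
and let $\fr{e}\in[0,1)$ be the representative of $e\in\Lambda$. Note that multiplication by $p$ is bijective on $\Lambda$ and on each $\Lambda_m$. We write $x^{a/m}$ for $y^a$. The decomposition of $\pi_*\cO_{Y_m}$ into eigensheaves is
\[
\pi_*\cO_{Y_m}=\bigoplus_{e\in\Lambda_m}\cO_e,\qquad \cO_0=\cO_{Y_1},\qquad \cO_e=x^{\fr{e}}\cI\quad(e\neq 0),
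\]
where $\cI$ is the ideal sheaf of the divisor $x=\infty$ on $Y_1$.

Since $m$ is invertible in $W(k)$, the sheaf $W_N(\pi_*\cO_{Y_m})$ is also a direct sum of eigensheaves. For $e\in\Lambda_m$, let $\cW_e$ be the one on which $\zeta\in\mu_m$ acts by $[\zeta]^{m\fr{e}}$. From the formula $[u](a_i)_i=(u^{p^i}a_i)_i$, we see that
\begin{equation}
\label{eigensheaf}
\cW_e=\left\{(a_0,\ldots,a_{N-1}),~a_i\in\cO_{p^ie}\right\}.
\end{equation}
This sheaf does not depend on the choice of an $m$ with $e\in\Lambda_m$. The operator $F$ sends $\cW_e$ to $\cW_{pe}$, and $V$ sends $\cW_{pe}$ to $\cW_e$. When $B$ is perfect, we get a decomposition
\[
D(Y_m)=\bigoplus_{e\in\Lambda_m}D_e,\qquad D_e:=H^1(Y_1,\cW_e)/F^NH^1(Y_1,\cW_{p^{-N}e}),
\]
with operators $F:D_e\to D_{pe}$ and $V:D_{pe}\to D_e$.

\subsection{Characters with the same digits}

We keep a perfect $k$-algebra $B$ and a point $Q\in S(B)$, and we compare the modules $D_e$ for different $e$.

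\begin{definition}
The \emph{digits} of $e\in\Lambda$ are the integers
\[
d_t(e):=p\fr{p^te}-\fr{p^{t+1}e}\in\{0,\ldots,p-1\},\qquad t\in\Z.
\]
Two non-zero elements $e,e'$ of $\Lambda$ are \emph{$r$-close} if $d_t(e)=d_t(e')$ for $-r\leq t<r$.
\end{definition}

Thus $d_t(e),d_{t+1}(e),\ldots$ are the successive digits of the real number $\fr{p^te}$ in base $p$. If $e,e'$ are $(r+1)$-close, then $pe,pe'$ are $r$-close.

\begin{proposition}
\label{digits}
To each pair of $N$-close elements $e,e'$ is attached a $W(B)$-linear isomorphism $\theta_{e,e'}:D_e\to D_{e'}$, compatible with base change, in such a way that
\begin{itemize}
\item[(i)] if $e,e',e''$ are $N$-close, then $\theta_{e',e''}\circ\theta_{e,e'}=\theta_{e,e''}$;
\item[(ii)] if $e,e'$ are $(N+1)$-close, then
\[
F\circ\theta_{e,e'}=\theta_{pe,pe'}\circ F,\qquad \theta_{e,e'}\circ V=V\circ\theta_{pe,pe'}.
\]
\end{itemize}
\end{proposition}

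\begin{proof}
For any non-zero $e,e'$, the description (\ref{eigensheaf}) gives a bijection of sheaves of sets
\begin{equation}
\label{deftheta}
\Theta_{e,e'}:\cW_e\to\cW_{e'},\qquad \left(x^{\fr{p^ie}}b_i\right)_i\mapsto\left(x^{\fr{p^ie'}}b_i\right)_i,\qquad b_i\in\cI,
\end{equation}
and these bijections are transitive.

Set $\delta_t:=\fr{p^te'}-\fr{p^te}$. The equality $d_t(e)=d_t(e')$ means that $\delta_{t+1}=p\delta_t$. Assume that $e,e'$ are $N$-close, and let $-N\leq t\leq 0$. Then $\delta_{t+i}=p^i\delta_t$ for $0\leq i\leq N-1$. Hence, over the open subset $U\subset Y_1$ where $x\neq 0,\infty$, the map $\Theta_{p^te,p^te'}$ is the multiplication by $[x^{\delta_t}]$ in the ring $W_N(\pi_*\cO_{Y_m})$, where $m$ is a common denominator for $e$ and $e'$.

The complement of $U$ contains no component of any fiber, so it is a relative Cartier divisor, and restriction to $U$ is injective on all the sheaves $\cW_e$. We may therefore check identities over $U$. In particular $\Theta_{p^te,p^te'}$ is $W(B)$-linear for $-N\leq t\leq 0$. From the formulas
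\begin{equation}
\label{teich}
F([u]a)=[u^p]F(a),\qquad [u]V(a)=V([u^p]a),
\end{equation}
and from $\delta_0=p^N\delta_{-N}$, we get
\[
\Theta_{e,e'}\circ F^N=F^N\circ\Theta_{p^{-N}e,p^{-N}e'}.
\]
Thus $\Theta_{e,e'}$ induces an isomorphism $\theta_{e,e'}:D_e\to D_{e'}$, and (i) holds.

Under the hypothesis of (ii), the isomorphism $\theta_{pe,pe'}$ is defined, and it comes from the multiplication by $[x^{\delta_1}]=[x^{p\delta_0}]$. The two identities follow again from (\ref{teich}).
\end{proof}

\begin{remark}
The first case is instructive. For $e\neq0$, the Frobenius map from $H^1(\cO_e)$ to $H^1(\cO_{pe})$ is the map on $H^1(\cI)$ induced by $b\mapsto x^{d_0(e)}b^p$. There are only $p$ such maps. If $Q\in S(k)$ differs from $P$ and none of them is injective, then $C_m$ has $a$-number at least $m-1$ for every $m$ prime to $p$.
\end{remark}

\section{Trivializations}
\label{sec2}

We want all the modules $D_e$ to be copies of $D(C)$, in a way that respects the operators. For a perfect $k$-algebra $B$, we write $C_B=C\times\Spec B$; by Lemma \ref{basechange}, we have $D(C_B)=D(C)\otimes_{W(k)}W(B)$. We set
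\[
m_0:=p^{2N+2}+1.
\]

\begin{definition}
Let $B$ be a perfect $k$-algebra and $Q\in S(B)$. A \emph{trivialization} of $Q$ is a family of $W(B)$-linear isomorphisms
\[
\tau_e:D_e\to D(C_B),\qquad e\in\Lambda_{m_0},
\]
which satisfies
\begin{itemize}
\item[(T1)] $\tau_{pe}\circ F=F\circ\tau_e$ and $\tau_e\circ V=V\circ\tau_{pe}$ for all $e$;
\item[(T2)] $\tau_{e'}\circ\theta_{e,e'}=\tau_e$ whenever $e,e'$ are $N$-close.
\end{itemize}
\end{definition}

Lemma \ref{basechange} shows that a trivialization can be transported along any homomorphism of perfect $k$-algebras.

\subsection{From one covering to the whole tower}

A trivialization involves only the curve $Y_{m_0}$, but it governs all the $Y_m$.

\begin{proposition}
\label{extension}
If $Q$ admits a trivialization, then there are isomorphisms $\tau_e:D_e\to D(C_B)$, for all $e\in\Lambda$, which satisfy {\rm (T1)}.
\end{proposition}

\begin{proof}
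We first show that every non-zero $e\in\Lambda$ is $(N+1)$-close to an element of $\Lambda_{m_0}$. Let $j$ be the integer part of $p^{2N+2}\fr{p^{-N-1}e}$. Since $0\leq j<p^{2N+2}$, we have
\[
\frac{j}{p^{2N+2}}\leq\frac{j+1}{m_0}<\frac{j+1}{p^{2N+2}}\leq 1.
\]
Hence $\frac{j+1}{m_0}$ and $\fr{p^{-N-1}e}$ have the same first $2N+2$ digits, and the non-zero element $e':=p^{N+1}\frac{j+1}{m_0}$ of $\Lambda_{m_0}$ is $(N+1)$-close to $e$.

The map $\tau_0$ is given. For $e\neq 0$, we choose any $e'\in\Lambda_{m_0}$ that is $N$-close to $e$, and set $\tau_e:=\tau_{e'}\circ\theta_{e,e'}$. By (T2) and Proposition \ref{digits} (i), the result does not depend on $e'$.

To check (T1), we take for $e'$ an element that is $(N+1)$-close to $e$. Then $pe'$ can be used to compute $\tau_{pe}$, and Proposition \ref{digits} (ii) gives
\begin{align*}
\tau_{pe}F&=\tau_{pe'}\theta_{pe,pe'}F=\tau_{pe'}F\theta_{e,e'}=F\tau_{e'}\theta_{e,e'}=F\tau_e,\\
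\tau_eV&=\tau_{e'}\theta_{e,e'}V=\tau_{e'}V\theta_{pe,pe'}=V\tau_{pe'}\theta_{pe,pe'}=V\tau_{pe}.\qedhere
\end{align*}
\end{proof}

\subsection{Existence of trivializations}

We start from the most degenerate point of the family.

\begin{lemma}
\label{origin}
For $Q=P$, restriction to the component $C\times\{1\}$ of $Y_{m_0}(P)$ defines a trivialization.
\end{lemma}

\begin{proof}
By Lemma \ref{normalization}, $D(Y_{m_0}(P))$ is the direct sum of the modules $D(C\times\{\zeta\})$, which $\mu_{m_0}$ permutes simply transitively. The projection to one summand is thus an isomorphism on each eigenspace, and it commutes with $F$ and $V$. On $C\times\{1\}$ all powers of $y$ are equal to $1$, so (T2) follows from (\ref{deftheta}).
\end{proof}

We now deform this trivialization. Let $\ell$ be the length of the $W(k)$-module $D(C)$, and set
\begin{equation}
\label{defc}
c:=m_0^2(g^2+\ell^2).
\end{equation}
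This constant does not depend on $d$. Let $R$ be the completed local ring of $S$ at $P$, with maximal ideal $\m$; it is a power series ring in $d$ variables.

\begin{proposition}
\label{formal}
There is an ideal $I\subset\m$, generated by at most $c$ elements, such that for every prime $\p\supset I$ of $R$ the universal polynomial $Q\in S(R)$ admits a trivialization over the perfection of $R/\p$.
\end{proposition}

\begin{proof}
Let $Y:=Y_{m_0}(Q)$, a nodal curve over $R$, and $G:=\Pic^0_{Y/R}$. Two hyperplane sections of $Y$ that are disjoint on the special fiber are disjoint everywhere. So $Y$ is covered by two affine open subsets, and Lemma \ref{cartier} applies to its base changes. We obtain the conditions (T1) and (T2) in turn.

\emph{First step.} The special fiber of $G$ is an extension of the abelian variety
\[
A_0:=\prod_{\zeta\in\mu_{m_0}}J(C\times\{\zeta\})
\]
by a torus. Over each ring $R/\m^{i+1}$, this torus lifts uniquely to a split subtorus of $G$, and the quotient $A_i$ is an abelian scheme; this is the formal Raynaud extension, see \cite[II.1]{fc}. By uniqueness, $\mu_{m_0}$ acts on $A_i$.

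The $A_i$ form a deformation of $A_0$. The universal deformation ring of $A_0$ in characteristic $p$ is a power series ring in $(m_0g)^2$ variables. Let $I_1\subset\m$ be the ideal generated by the images of these variables, and $R':=R/I_1$. Over the artinian quotients of $R'$, we have compatible isomorphisms between the $A_i$ and the constant deformations of $A_0$, lifting the identity. They are $\mu_{m_0}$-equivariant by rigidity of homomorphisms of abelian schemes.

We complete along the unit sections. Formal Lie groups and their homomorphisms are given by power series without constant term, so we can pass to the limit over $i$. We obtain a sequence of formal Lie groups over $R'$
\[
0\to\widehat{\G}_m^{\,t}\to\widehat{G}_{R'}\to\widehat{A}_{0,R'}\to 0,
\]
which is exact on Lie algebras, and whose second map is equivariant.

Let $B'$ be the perfection of $R'$, that is, its direct limit under Frobenius. It is a local ring with residue field $k$. Over $B'$, the above sequence gives an exact sequence of Cartier modules, as one sees by filtering by the powers of $V$. The operator $F$ is bijective on the first of these modules, which is $W(B')^t$. Lemma \ref{cartier} now gives an equivariant isomorphism
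\[
D(Y_{B'})\simeq\bigoplus_{\zeta\in\mu_{m_0}}D(C_{B'}),
\]
compatible with $F$ and $V$. Projecting to the summand $\zeta=1$, we get isomorphisms $\tau_e:D_e\to D(C_{B'})$ for $e\in\Lambda_{m_0}$. They satisfy (T1), and they specialize under $B'\to k$ to those of Lemma \ref{origin}.

\emph{Second step.} For $N$-close elements $e,e'$ of $\Lambda_{m_0}$, consider the $W(B')$-linear endomorphism
\[
\varphi_{e,e'}:=\tau_{e'}\circ\theta_{e,e'}\circ\tau_e^{-1}-1
\]
of $D(C_{B'})$. Write $D(C)\simeq\bigoplus_{j=1}^sW_{n_j}(k)$, with $n_j\geq1$ and $\sum n_j=\ell$, so that $D(C_{B'})\simeq\bigoplus_jW_{n_j}(B')$. The map $\varphi_{e,e'}$ is determined by the images of the $s\leq\ell$ generators, and each image has $\ell$ Witt coordinates. When $e,e'$ vary, we obtain at most $m_0^2\ell^2$ elements of $B'$. They lie in the maximal ideal, since (T2) holds at $P$.

For each of these elements, we choose an element of $\m$ whose image in $B'$ is a $p^a$-th power of it, for some $a\geq 0$. Let $I$ be the ideal generated by $I_1$ and the chosen elements. If $\p\supset I$ is prime, the homomorphism from $B'$ to the perfection of $R/\p$ kills all the above coordinates, because its target is reduced. After this base change the $\varphi_{e,e'}$ vanish, which is (T2).
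\end{proof}

It remains to pass from formal solutions to solutions over $k$.

\begin{proposition}
\label{existence}
Assume that $d>c$. There is a locally closed subvariety $Z\subset S\setminus\{P\}$, of dimension at least $d-c$, such that every $Q\in Z(k)$ admits a trivialization.
\end{proposition}

\begin{proof}
Let $\p$ be a minimal prime over the ideal $I$ of Proposition \ref{formal}. By Krull's theorem its height is at most $c$. Let $\q$ be its inverse image in $\cO(S)$. As $R$ is flat over $\cO(S)$, the height of $\q$ is at most $c$ as well. Thus $A:=\cO(S)/\q$ is a domain of dimension at least $d-c>0$, and it is a subring of the perfection $B$ of $R/\p$.

The ring $B$ is the filtered union of the perfections of its finitely generated $A$-subalgebras $A'$, and $W_N$ commutes with filtered unions. The modules $D_e$ and the maps $F$, $V$, $\theta_{e,e'}$ are defined over the perfection of $A$, and the modules are finitely presented by Lemma \ref{basechange}. A trivialization consists of finitely many isomorphisms, subject to finitely many identities that can be checked on generators. Hence the trivialization over $B$ comes from one over the perfection of some $A'$.

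Every $k$-point of $\Spec A'$ extends to this perfection, so its image in $S(k)$ admits a trivialization. By Chevalley's theorem, the image of $\Spec A'$ contains a non-empty open subset of $\Spec A$. Removing $P$ from this subset gives $Z$.
\end{proof}

\section{The $p$-divisible groups in the tower}
\label{sec3}

\subsection{Recognizing the powers of a $p$-divisible group}

A $p$-divisible group over $k$ is determined by one of its truncations. We need the level of truncation to be the same for all the powers of a given group.

\begin{lemma}
\label{cutoff}
Let $X$ be a local-local $p$-divisible group over $k$, with Cartier--Dieudonn\'e module $M$. There exists $N\geq1$ with the following property. Let $m\geq 1$, and let $X'$ be a local-local $p$-divisible group with module $M'$. If
\[
M'/(F^NM'+V^NM')\simeq\left(M/(F^NM+V^NM)\right)^m
\]
as modules with operators $F$ and $V$, then $X'\simeq X^m$.
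\end{lemma}

\begin{proof}
Let $\mathfrak{a}$ be the ideal generated by $F$ and $V$ in the Dieudonn\'e ring. It acts nilpotently on $M/p^iM$ and on $M'/p^iM'$ for every $i$. If $X=0$, we can therefore take $N=1$.

Assume that $X\neq 0$. Let $n_X\geq 1$ be the smallest integer $i$ such that $X[p^i]$ determines $X$ up to isomorphism, and let $\gamma_X(i)$ be the dimension of the group scheme of automorphisms of $X[p^i]$. By results of Vasiu \cite{vas} and of Gabber and Vasiu \cite{gv}, we have
\[
\gamma_X(1)<\gamma_X(2)<\cdots<\gamma_X(n_X)=\gamma_X(n_X+1)=\cdots
\]
The scheme of automorphisms is open in the group scheme of endomorphisms, so both have the same dimension. It follows that $\gamma_{X^m}=m^2\gamma_X$, and hence that $n_{X^m}=n_X$ for all $m$.

Set $i:=n_X$, and choose $N$ such that $\mathfrak{a}^{N-1}M\subset p^iM$. Let $L:=M'/p^iM'$. Reducing the given isomorphism modulo $p^i$, we get
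\[
L/(F^NL+V^NL)\simeq(M/p^iM)^m.
\]
The right hand side is killed by $\mathfrak{a}^{N-1}$, so that
\[
\mathfrak{a}^{N-1}L\subset F^NL+V^NL\subset\mathfrak{a}^NL.
\]
By nilpotence, these three modules vanish. Thus $L\simeq(M/p^iM)^m$, that is, $X'[p^i]\simeq X^m[p^i]$. Since $i=n_{X^m}$, we conclude that $X'\simeq X^m$.
\end{proof}

\subsection{The main theorem}

We now let $X$ be the local-local part of $J(C)[p^\infty]$, and we take for $N$ an integer given by Lemma \ref{cutoff}. The constant $c$ of (\ref{defc}) then depends only on $J(C)[p^\infty]$.

For $Q\neq P$, the action of $\Z_p[\mu_m]$ splits the local-local part of $J(C_m)[p^\infty]$ into factors $X_\oo$, indexed by the orbits $\oo$ of multiplication by $p$ on $\Lambda_m$.

\begin{theorem}
\label{main2}
Let $d>c$, and let $P$ be a monic polynomial of degree $d$ whose roots are simple and are not branch points of $z$. In the space of monic polynomials of degree $d$, there is a locally closed subvariety $Z$ of codimension at most $c$ such that, for every $Q\in Z(k)$,
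\begin{itemize}
\item[(i)] the function $x=Q(z)/P(z)$ on $C$ is not constant, and has simple zeros and poles;
\item[(ii)] for every $m$ prime to $p$ and every orbit $\oo\subset\Lambda_m$, we have $X_\oo\simeq X^{\#\oo}$;
\item[(iii)] if $n$ is the degree of $x$, then for every $m$ prime to $p$ we have
\[
J(C_m)[p^\infty]\simeq J(C)[p^\infty]^m\times\left(\mu_{p^\infty}\times\Q_p/\Z_p\right)^{(m-1)(n-1)}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
We take the subvariety $Z$ of Proposition \ref{existence}. Assertion (i) holds since $Z\subset S\setminus\{P\}$.

By Lemma \ref{normalization}, we have an equivariant isomorphism $D(Y_m)\simeq D(C_m)$. By (\ref{smoothcase}), the quotient of the module of $X_\oo$ by the images of $F^N$ and $V^N$ is therefore $\bigoplus_{e\in\oo}D_e$. Proposition \ref{extension} gives an isomorphism
\[
\bigoplus_{e\in\oo}D_e\simeq D(C)\otimes_{W(k)}W(k)^{\oo},
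\]
under which $F$ and $V$ become $F\otimes\phi$ and $V\otimes\phi^{-1}$. Here $\phi$ is the Frobenius-semilinear bijection of $W(k)^\oo$ that sends the basis vector of index $e$ to the one of index $pe$. As $k$ is algebraically closed, $W(k)^\oo$ has a basis fixed by $\phi$. Hence $\bigoplus_{e\in\oo}D_e\simeq D(C)^{\#\oo}$, and (ii) follows from Lemma \ref{cutoff}.

Taking the product over the orbits, we see that the local-local part of $J(C_m)[p^\infty]$ is $X^m$. The covering $C_m\to C$ is totally ramified at $2n$ points and unramified elsewhere, so the genus of $C_m$ is
\[
g_m=mg+(m-1)(n-1).
\]
The $p$-rank of $C$ is $g-\dim X$, and that of $C_m$ is $g_m-m\dim X$. The latter is thus $m$ times the former, plus $(m-1)(n-1)$. This determines the \'etale and multiplicative parts, and proves (iii).
\end{proof}

This proves Theorem \ref{main}. Let us translate assertion (ii) in terms of character sums. Suppose that $C$ and $x$ are defined over $\F_q$, and let $\chi$ be a non-trivial character of $\F_q^\times$ with values in $W(\F_q)^\times$. We set
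\[
L(x,\chi;T):=\exp\Big(\sum_{r\geq1}\frac{T^r}{r}\sum_{u}\chi\big(\No_{\F_{q^r}/\F_q}x(u)\big)\Big),
\]
where $u$ runs over the points of $C(\F_{q^r})$ that are neither zeros nor poles of $x$.

\begin{corollary}
\label{Lfunctions}
Let $x$ be as in Theorem \ref{main2}, and let $\xi$ be the Newton polygon of $C$. For every finite field of definition $\F_q$ and every non-trivial $\chi$, the $q$-adic Newton polygon of $L(x,\chi;T)$ is $\xi\oplus\ord^{n-1}$.
\end{corollary}

\begin{proof}
Let $m$ be the order of $\chi$. The $L$-function is the reciprocal characteristic polynomial of the $q$-Frobenius on a non-trivial eigenspace of $H^1_{\rm cris}(C_m)$, and its degree is $2g-2+2n$. If $\oo$ is the orbit of this eigenspace, its slopes are those of the $\oo$-part of $H^1_{\rm cris}(C_m)$, with multiplicities divided by $\#\oo$. By Theorem \ref{main2} (ii), the slopes other than $0$ and $1$ are those of $X$.

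For $e\in\oo$, the $e$-eigenspace of $H^1(C_m,\cO)$ is the $H^1$ of a line bundle of degree $-n$ on $C$, so it has dimension $g+n-1$. The $\oo$-part of the formal group of $J(C_m)$ thus has dimension $\#\oo\,(g+n-1)$, of which $\#\oo\dim X$ comes from $X_\oo$. Hence the slope $0$ has multiplicity $g-\dim X+n-1$ in the $L$-function. The value of the degree shows that the slope $1$ has the same multiplicity.
\end{proof}

\section{Curves with a prescribed non-ordinary part}
\label{sec4}

To deduce Theorem \ref{unlikely}, we need one curve to put at the bottom of the tower. We obtain it by smoothing a configuration of supersingular elliptic curves with many nodes. Below, the word \emph{invariant} stands either for the Newton polygon or for the Ekedahl--Oort type.

\begin{proposition}
\label{seed}
Let $\xi$ be the invariant of a principally polarized abelian variety of dimension $h\geq1$. There is a smooth curve over $k$ with invariant $\xi\oplus\ord^{(h-1)^2}$.
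\end{proposition}

\begin{proof}
For $h=1$ we take an elliptic curve, so we assume that $h\geq 2$. Let $E_1,\ldots,E_h$ be supersingular elliptic curves. Let $O$ be the universal deformation ring, in characteristic $p$, of $\prod E_i$ with its product polarization. It is a power series ring, whose tangent space is the space of symmetric $h\times h$ matrices.

By theorems of Oort \cite{oo01a,oo01b}, the closure of every Ekedahl--Oort stratum and of every Newton stratum of $\AA_h$ contains a superspecial point. All superspecial points have isomorphic polarized $p$-divisible groups \cite[\S6]{lo}. By the Serre--Tate theorem, there is therefore a prime $\p$ of $O$ at which the universal abelian scheme has invariant $\xi$.

For each pair $i<j$, glue $E_i$ to $E_j$ at two points, all the gluing points being distinct. We get a stable curve $\Gamma$ with $h(h-1)$ nodes, of genus $h+(h-1)^2$. Its universal deformation ring $\widetilde O$ in characteristic $p$ is a power series ring, and each node $\nu$ persists exactly along a divisor $t_\nu=0$, where $t_\nu$ is one of the variables. The abelian part of the Raynaud extension of the relative Jacobian is a principally polarized abelian scheme $A$ over $\widetilde O$ which deforms $\prod E_i$ \cite[II.1--2 and III.8]{fc}. It defines a morphism
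\[
\rho:\Spec\widetilde O\to\Spec O.
\]

We claim that, for each node $\nu_0$, the restriction of $\rho$ to the divisor $t_{\nu_0}=0$ is surjective on tangent spaces. Let $i<j$, and let $\nu\neq\nu_0$ be a node joining $E_i$ and $E_j$. Take the universal deformation of the genus two curve $E_i\cup_\nu E_j$, keep the other elliptic curves constant, and perform the remaining gluings along sections. This is a deformation of $\Gamma$ in which $\nu_0$ persists, and on which $A$ is the product of the Jacobian of the genus two curve by the other elliptic curves.

Now the Torelli map from genus two curves of compact type to $\AA_2$ is an isomorphism of stacks. (After adding a level structure, it is a proper bijective morphism of smooth threefolds, \'etale on the locus of smooth curves, and Zariski's main theorem applies.) So the image of the tangent map contains all the symmetric matrices supported on $\{i,j\}\times\{i,j\}$. When $i,j$ vary these matrices span the tangent space of $O$, which proves the claim.

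As a consequence, for each node $\nu$ we can write $\widetilde O=O[[w_1,\ldots,w_r]]$ with $w_1=t_\nu$. The ideal $\p\widetilde O$ is thus prime and contains no $t_\nu$, so the fiber of the universal curve at this prime is smooth. The formal group of its Jacobian is an extension of the formal group of the corresponding fiber of $A$ by a formal torus. Over an algebraically closed field, the two $p$-divisible groups therefore have isomorphic local-local parts. Comparing dimensions, we see that this smooth curve has invariant $\xi\oplus\ord^{(h-1)^2}$.

The curves with this invariant form a locally closed subset of $\MM_{h+(h-1)^2}$. We have shown that it is not empty, so it has a point over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unlikely}]
Every symmetric Newton polygon is that of a principally polarized abelian variety \cite{oo01b}, so Proposition \ref{seed} gives a curve $C$ with invariant $\xi\oplus\ord^f$. Let $x$ be a function on $C$ as in Theorem \ref{main}. The pair $(C,x)$ is defined over some finite field $\F_q$, hence so are all the curves $C_m$. Their invariants are
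\[
\xi^m\oplus\ord^{mf+(m-1)(n-1)},
\]
and their genera $g_m$ are $O(m)$.

Assume that $\xi$ is not ordinary. If it is an Ekedahl--Oort type, the $a$-number of $C_m$ is at least $m$, so its stratum has codimension at least $m(m+1)/2$.

If it is a Newton polygon, the codimension of the stratum is the number of lattice points $(i,j)$ with $0\leq i\leq g_m$ and $j\geq0$ that lie strictly below the polygon \cite{oo01b}. This number is positive. Up to an integral translation, the region in question is the dilation by $m$ of the corresponding region for $\xi$, whose area $a$ is positive. The codimension is therefore asymptotic to $am^2$.

In both cases the codimension is at least $\kappa g_m^2$ for some $\kappa>0$, and it exceeds $3g_m-3$ when $m$ is large.
\end{proof}

\end{document}
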